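# The harmonic oscillator on the Moyal–Groenewold plane: the optimal order of the Hörmander calculus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arhancet, Hagedorn, Kriegler and Portal proved that the shifted harmonic oscillator on the Moyal–Groenewold plane $\mathbb R^d_\Theta$ has a bounded Hörmander functional calculus of any order $s>d+\frac12$. For $d\ge2$ and every $\Theta$, we show that the calculus of order $s$ is bounded on all the spaces $L^p(\mathbb R^d_\Theta)$, $1<p<\infty$, if and only if $s\ge\frac d2$. For fixed $p$, the critical order is $d|\frac1p-\frac12|$ when $|\frac1p-\frac12|\ge\frac1d$, and in a larger range if $\Theta$ is invertible. However, when $\Theta\neq0$, the Euclidean formula for the critical order fails on an interval of exponents. We also prove that the shifted sum of squares of any $\Theta$-Weyl $n$-tuple on any UMD space has a Hörmander calculus of every order $s>\frac n2$, which is optimal.

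# Chapter 1. Introduction

## 1.1 Introduction

The spectral theorem attaches a bounded operator $f(B)$ to every bounded Borel function $f$ and every self-adjoint operator $B$ on an $L^2$-space. Boundedness on $L^p$ requires some smoothness of $f$. For the Laplacian, the number of derivatives needed to cover all $1<p<\infty$ is half the dimension. On a noncommutative space it is less clear which dimension matters. The harmonic oscillator on the Moyal–Groenewold plane is a natural test case, since it is a sum of $2d$ squares on a deformation of a $d$-dimensional space.

**Hörmander functional calculus.** Fix a non-zero function $\eta\ge0$ in $C_c^\infty(0,\infty)$. For $s>\frac12$, the space $\mathrm{Hör}^s_2(\mathbb R_+^*)$ is defined by the norm
$$\|f\|_{(s)}=\sup_{t>0}\|\eta f(t\,\cdot)\|_{W^{s,2}(\mathbb R)}.$$
A sectorial operator $B$ has a *Hörmander calculus of order $s$* if $\|f(B)\|\lesssim\|f\|_{(s)}$ for all $f\in H_0^\infty(\Sigma_\omega)$, for some admissible angle $\omega$. Throughout, we write $\delta=|\frac1p-\frac12|$.

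For the Laplacian on $\mathbb R^d$, the expected critical order on $L^p$ is
$$\max\{\tfrac12,\ d\delta\}.\tag{1.1}$$
For the Hermite operator in dimension $d\ge2$, any order $s>\frac d2$ suffices [DOS02]. The sharp Bochner–Riesz index for $\delta\ge\frac1d$ is due to Karadzhov [Kar94]; see also [COSY16]. Lee and Ryu [LR22] discovered that the Euclidean index is wrong for certain smaller values of $\delta$.

Related noncommutative results concern operator-valued Hermite expansions [Xu22] and Schur multipliers [CGPT23]. Sharp estimates for the noncommutative Laplacian in dimension two are in [Lai22] and [LL26].

**The harmonic oscillator on the Moyal–Groenewold plane.** Let $d\ge2$, let $\mathcal A=-\sum\partial_k^2+\sum X_k^2$ act on $L^p(\mathbb R^d_\Theta)$, and let $\alpha$ be its spectral gap. Let $s_p$ be the infimum of the orders of Hörmander calculus of $\mathcal A-\alpha$. The main theorem of Arhancet, Hagedorn, Kriegler and Portal [AHKP] gives $s_p\le d+\frac12$, and by interpolation $s_p\le\frac12+2d\delta$. We know of no later improvement.

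Put $d_\Theta=d+\frac12$ if $\Theta$ is invertible, and $d_\Theta=d$ otherwise. Theorem 4.3 states that
$$d\delta\ \le\ s_p\ \le\ \sigma_p\overset{\rm def}=\max\Big\{d\delta,\ \frac12+\Big(d-\frac{d_\Theta}2\Big)\delta\Big\}.\tag{1.2}$$
Hence **the least order valid for all $p$ is exactly $\frac d2$**, and $s_p=d\delta$ whenever $\delta\ge1/d_\Theta$. For $d=2$ and $\Theta\ne0$, this reads $s_p=1-\frac2p$ for $p\ge10$.

One would like (1.1) to hold for every $p$. We disprove this: if $\Theta\ne0$, then
$$s_p\ge\frac38+\frac{d+1}4\,\delta.\tag{1.3}$$
This exceeds (1.1) when $\frac1{2d+2}<\delta<\frac3{6d-2}$, for instance when $d=2$ and $3<p<5$. We do not determine $s_p$ for $0<\delta<1/d_\Theta$.

**Weyl tuples on UMD spaces.** For general $\Theta$-Weyl $n$-tuples, the order $s>\frac{n+1}2$ is obtained in [AHKP] on the $L^p$-spaces of injective von Neumann algebras. On UMD spaces, that paper obtains only an $H^\infty$ calculus of angle greater than $\frac\pi2$. Weyl pairs on UMD lattices were treated in [NPS23].

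Theorem 2.7 gives **the optimal order $s>\frac n2$ on every UMD space**. Its proof also shows that Hörmander's theorem for scalar Fourier multipliers holds in every UMD space (Corollary 2.8). This answers a question of Hytönen [Hyt10], whose smoothness condition depends on type and cotype.

**Approach and structure of the paper.** Chapter 2 uses finite propagation speed, as in [COSY16], to reduce to compactly supported kernels. We combine a variant of Bourgain's translation lemma with convexity, choosing the translations independently at different scales.

In Chapter 3 we adapt the restriction method of Fefferman, Stein and Tomas [Fef73], [Tom75]. Localisation to a ball is replaced by two-sided operator weights, suggested by Pisier's vector-valued $L^p$-norms [Pis98]. Separating left from right multiplication then lowers the effective dimension from $2d$ to $d$. We sum the scales by an argument modelled on the noncommutative Burkholder inequality [JX03]; compare the scalar results of [See88].

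Chapter 4 contains the counterexamples and the main theorem.

## 1.2 Preliminaries

We write $B_\rho$ for the closed ball of radius $\rho$ centred at $0$, and $\langle t\rangle=(1+|t|^2)^{1/2}$. Implicit constants never depend on the scale parameters.

**Weyl tuples.** The following facts are in [AHKP, Chapter 2]. Let $\Theta\in M_n(\mathbb R)$ be skew-symmetric. A $\Theta$-Weyl tuple on a Banach space $X$ consists of bounded $C_0$-groups satisfying $e^{itA_j}e^{isA_l}=e^{i\Theta_{jl}ts}e^{isA_l}e^{itA_j}$. Put
$$W(u)=e^{-\frac i2\sum_{j<l}\Theta_{jl}u_ju_l}\,e^{iu_1A_1}\cdots e^{iu_nA_n},\qquad W(k)=\int k(u)W(u)\,du.\tag{1.4}$$
Then $W(u)W(v)=e^{\frac i2\langle u,\Theta v\rangle}W(u+v)$.

For the universal tuple we write $U$ instead of $W$. Thus $U(u)g(x)=e^{\frac i2\langle u,\Theta x\rangle}g(x-u)$. Its sum of squares $L$ is self-adjoint on $L^2(\mathbb R^n)$. With $\tilde f(x)=W(-x)f$, we have
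$$W(u)W(k)=W(U(u)k),\qquad \widetilde{W(k)f}=U(k)\tilde f.\tag{1.5}$$

Let $\pm i\alpha_1,\dots,\pm i\alpha_\kappa$, with $\alpha_j>0$, be the non-zero eigenvalues of $\Theta$, and put $\alpha=\sum\alpha_j$. The closure $\mathcal A$ of $\sum A_j^2$ satisfies $e^{-z\mathcal A}=W(p_z)$ for $\operatorname{Re}z>0$, where
$$p_z(u)=(4\pi z)^{-n/2}\prod_j\frac{z\alpha_j}{\sinh z\alpha_j}\;e^{-\frac14\langle Zu,u\rangle},\qquad Z=|\Theta|\coth(z|\Theta|).\tag{1.6}$$
Here $Z=1/z$ on $\ker\Theta$. Note that $\sup_{t>0}e^{\alpha t}\|p_t\|_1<\infty$.

If $X$ is UMD, then $\mathcal A$ has a bounded $H^\infty(\Sigma_\omega)$ calculus for $\omega>\frac\pi2$, by [AHKP, Sections 2.2 and 2.4]. The separability assumed there is removed by passing to separable invariant subspaces.

**Kernels of spectral multipliers.** Write $u=(u',u'')\in\operatorname{Ran}\Theta\oplus\ker\Theta$ and $m=n-2\kappa$. For a Schwartz function $F$ on $[0,\infty)$, the Laguerre expansion [Tha93] gives $F(L)=U(k_F)$, where
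$$k_F(u)=\sum_{\nu\in\mathbb N_0^\kappa}\ell_\nu(u')\int_{\mathbb R^m}F(\lambda_\nu+|\xi|^2)e^{i\langle\xi,u''\rangle}\frac{d\xi}{(2\pi)^m},\qquad\lambda_\nu=\sum_j(2\nu_j+1)\alpha_j.\tag{1.7}$$
The $\ell_\nu$ are orthogonal, have equal $L^2$-norms, and satisfy $(-\Delta+\frac14|\Theta u'|^2)\ell_\nu=\lambda_\nu\ell_\nu$. The map $F\mapsto k_F$ is continuous between Schwartz spaces. We put $F(\mathcal A)=W(k_F)$.

The standard estimates for the Hermite operator give, for integers $a,b\ge0$,
$$\big\||u'|^a\nabla^bk_F\big\|_2^2\lesssim\int\lambda^{a+b}|F(\lambda)|^2\,d\mu_0(\lambda).\tag{1.8}$$
Here $\mu_0$ is the image of counting measure times Lebesgue measure under $(\nu,\xi)\mapsto\lambda_\nu+|\xi|^2$. If $\Theta=0$, then $d\mu_0=c\lambda^{n/2-1}d\lambda$. If $\Theta\ne0$, summing first over $\nu_1$ gives $\mu_0([t,t+1])\lesssim\langle t\rangle^{n/2-1}$.

We also use that $\cos(t\sqrt L)$ has propagation speed at most one (see [Sik04]).

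**Rademacher bounds.** For a sequence $(S_j)_{j\ge0}$ of operators, let $\mathcal R(S_j)$ be the least $C$ such that
$$\mathbb E\Big\|\sum\varepsilon_jS_jx_j\Big\|^2\le C^2\,\mathbb E\Big\|\sum\varepsilon_jx_j\Big\|^2$$
for all finite sums. In contrast with $R$-boundedness, each index is used only once. This quantity is subadditive and submultiplicative.

If $\sum_\nu|c_{j,\nu}|\le1$ for every $j$, then
$$\mathcal R\Big(\sum_\nu c_{j,\nu}S_{j,\nu}\Big)\le2\sup_{(\nu_j)}\mathcal R(S_{j,\nu_j}).\tag{1.9}$$
Indeed, choose the $\nu_j$ independently, with probabilities proportional to $|c_{j,\nu}|$, and apply the contraction principle.

For UMD spaces we refer to [HNVW16]. For the Khintchine inequalities, cotype and UMD property of noncommutative $L^p$-spaces, we refer to [PX03].

# Chapter 2. $\Theta$-Weyl tuples on UMD spaces

## 2.1 Reduction to compactly supported kernels

Fix a large integer $K$.

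**Definition 2.1.** Let $T\ge2$. A *$T$-packet* is an even Schwartz function $G$ such that $\operatorname{supp}\hat G\subset[-T,T]$, $\|G\|_2\le1$, and $|G(t)|\le(T\langle t\rangle)^{-K}$ whenever $|t|\notin[\frac14,4]$.

Since $\|G'\|_2\le T$, we have $\sum_I\sup_I|G|^2\lesssim T$ for any partition of $\mathbb R$ into intervals $I$ of length $1/T$. Hence, for every positive measure $\mu$ on $[0,\infty)$,
$$\int\Big|G\Big(\frac{\sqrt\lambda}R\Big)\Big|^2d\mu\lesssim T\sup_{R^2/16\le N\le16R^2}\mu\Big(\Big[N,N+\frac{R^2}T\Big]\Big)+T^{-2K}\int\Big\langle\frac\lambda{R^2}\Big\rangle^{-K}d\mu.\tag{2.1}$$

**Lemma 2.2.** *Let $R\ge1$, let $G$ be a $T$-packet, and write $G(\sqrt L/R)=U(k)$. Then $\operatorname{supp}k\subset B_{T/R}$. For every integer $0\le a\le K-2n-1$,*
$$\int\langle u'/R\rangle^a\big(|k|+R^{-1}|\nabla k|\big)\,du\lesssim T^{n/2}.$$

*Proof.* The support property follows from finite propagation speed. Suppose that $\Theta\ne0$. By (1.8) and (2.1),
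$$\int\langle u'/R\rangle^{2a+2n}\big(|k|+R^{-1}|\nabla k|\big)^2du\lesssim R^n(1+T/R^2).$$
Moreover,
$$\int_{B_{T/R}}\langle u'/R\rangle^{-2n}du\lesssim(T/R)^n\min(1,R^2/T)^{2\kappa}.$$
Since $\kappa\ge1$, the Cauchy–Schwarz inequality gives the result. If $\Theta=0$, the factor $1+T/R^2$ is absent and the same argument applies. ∎

**Proposition 2.3.** *Let $X$ be UMD and $\sigma\ge\frac12$. Suppose that, for all $T\ge2$ and all sequences $(G_j)_{j\ge0}$ of $T$-packets,*
$$\mathcal R\big(G_j(2^{-j}\sqrt{\mathcal A})\big)\lesssim T^\sigma.\tag{2.2}$$
*Then $\|F(\mathcal A)\|\lesssim\|F\|_{(s)}$ for $s>\sigma$ and $F\in C_c^\infty(1,\infty)$.*

*Proof.* Let $\psi(\lambda)=\lambda(1+\lambda)^{-2}$ and $\psi_j=\psi(4^{-j}\mathcal A)$. The $H^\infty$ calculus bounds all finite sums $\sum\pm\psi_j$ uniformly. Since
$$\sum_j\psi_jS_j\psi_j=\mathbb E\Big(\sum_i\varepsilon_i\psi_i\Big)\Big(\sum_j\varepsilon_jS_j\psi_j\Big),$$
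we have $\|\sum_j\psi_jS_j\psi_j\|\lesssim\mathcal R(S_j)$.

A dyadic partition of unity gives a finite sum
$$F(\lambda)=\sum_{j\ge0}\psi(4^{-j}\lambda)^2F_j(2^{-j}\sqrt\lambda),$$
where $F_j$ is even, supported in $\frac12\le|t|\le2$, and $\|F_j\|_{W^{s,2}}\lesssim\|F\|_{(s)}$.

Decompose $F_j=\sum_{l\ge1}F_{j,l}$ into smooth Littlewood–Paley pieces, with $\operatorname{supp}\hat F_{j,l}\subset[-2^l,2^l]$. Each $F_{j,l}$ is $C2^{-ls}\|F\|_{(s)}$ times a $2^l$-packet. The required pointwise decay holds because $F_{j,l}$ is the convolution of $F_j$ with a Schwartz function of width $2^{-l}$. Apply (2.2) for each $l$ and sum the series $\sum_l2^{l(\sigma-s)}$. ∎

Suppose that $f\in C_c^\infty(0,2\min_j\alpha_j)$. Then only $\nu=0$ contributes to (1.7), so
$$k_{f(\cdot-\alpha)}=\ell_0\otimes k_f^0.\tag{2.3}$$
Here $k^0_f$ is the kernel of $f(-\Delta)$ on $\ker\Theta$. It vanishes if $\Theta$ is invertible.

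**Lemma 2.4.** *Let $X$ be reflexive. Then $\mathcal A-\alpha$ has a Hörmander calculus of order $s$ if and only if $\|W(k_{f(\cdot-\alpha)})\|\lesssim\|f\|_{(s)}$ for all $f\in C_c^\infty(0,\infty)$. In that case the estimate holds for all Schwartz functions $f$.*

*Proof.* Let $f\in H_0^\infty(\Sigma_\omega)$ with $\omega>\frac\pi2$. It is the Laplace transform of an integrable function. By (1.6), there is therefore $k\in L^1$ with $f(\mathcal A-\alpha)=W(k)$ and $f(L-\alpha)=U(k)$.

Let $f_j$, $j\in\mathbb Z$, be the smooth dyadic pieces of $f$. Then $\|k_{f_j(\cdot-\alpha)}\|_1\lesssim_f2^{-c|j|}$ for some $c>0$. For $j\to+\infty$, this follows from Lemma 2.2 and the decomposition into packets above. For $j\to-\infty$, it follows from (2.3) and Euclidean scaling. Since $U$ is injective on $L^1$, these kernels sum to $k$. The partial sums of $\sum f_j$ have Hörmander norm $O(\|f\|_{(s)})$, which proves sufficiency.

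Conversely, a bounded calculus gives the estimate for linear combinations of the functions $e^{-t\lambda}$, $t>0$, by [AHKP, Section 1.2]. These combinations are dense in the Schwartz space of $[0,\infty)$. ∎

## 2.2 Rademacher bounds for integrable kernels

Put $\Lambda_{j,\nu}(t)=2^j(1-|2^jt-\nu|)_+$. The next lemma is a variant of [Bou86, Lemma 10]. Its proof uses random dyadic grids, as in [Hyt11]. It is essential that $\nu_j$ may depend on $j$.

**Lemma 2.5.** *Let $(e^{itB})$ be a bounded $C_0$-group on a UMD space $X$. If $N\ge2$ and the integers $\nu_j$ satisfy $|\nu_j|\le N$, then*
$$\mathcal R\Big(\int\Lambda_{j,\nu_j}(t)e^{itB}dt\Big)\lesssim\log N.$$

*Proof.* It suffices to treat convolution by $\Lambda_{j,\nu_j}$ on $L^2(\mathbb R;X)$. Indeed, one then applies the estimate to the functions $1_{[-r,r]}(t)e^{-itB}x_j$ and lets $r\to\infty$, as in the usual transference argument.

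Choose an integer $l\approx\log N$ with $2^l\ge2N$, and restrict $j$ to one residue class modulo $l$. Let $\mathcal D_j$ be the family of dyadic intervals of length $2^{-j}$. For $I\in\mathcal D_j$, put $I'=I-2^{-j}\nu_j$. Define
$$S_jf=\sum_I1_I\,2^j\int_{I'}f,$$
where the sum runs over those $I$ for which $I$ and $I'$ lie in the same member of $\mathcal D_{j-l}$.

If $\nu_j=0$, then $S_j$ is the conditional expectation onto $\sigma(\mathcal D_j)$. Otherwise, split these intervals into two classes such that the sets $I\cup I'$ are disjoint within each class. The part of $S_j$ coming from one class is
$$f\mapsto2\cdot1_{\bigcup I}\,\mathbb E\big(1_{\bigcup I'}f\,\big|\,\mathcal F_j\big),$$
where $\mathcal F_j$ is obtained from $\sigma(\mathcal D_j)$ by merging each pair $I,I'$.

Since $\sigma(\mathcal D_{j-l})\subset\mathcal F_j\subset\sigma(\mathcal D_j)$, the $\mathcal F_j$ form a filtration. Conditional expectations along a filtration are $R$-bounded on $L^2(\mathbb R;X)$, by the Stein–Bourgain inequality [HNVW16]. Together with the contraction principle, this gives $\mathcal R(S_j)\lesssim1$.

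Averaging over translations of the grid by $y\in[0,2^l]$ turns $S_j$ into convolution by $(1-2^{-l}|\nu_j|)\Lambda_{j,\nu_j}$. The scalar factor is at least $\frac12$. Summing over the $l$ residue classes finishes the proof. ∎

**Proposition 2.6.** *Let $A$ be a $\Theta$-Weyl tuple on a UMD space, and let $T\ge2$. Let $k_j$, $j\ge0$, be smooth functions supported in $B_{2^{-j}T}$, with $\|k_j\|_1\le a$ and $\|\nabla k_j\|_1\le2^jT$. Then*
$$\mathcal R(W(k_j))\lesssim(1+a)(\log T)^{n+1}.$$

*Proof.* Rescale and absorb the phase in (1.4) to write
$$W(k_j)=\int g_j(y)\,e^{i2^{-j}y_1A_1}\cdots e^{i2^{-j}y_nA_n}\,dy.$$
Here $\operatorname{supp}g_j\subset B_T$ and $\|g_j\|_1\le a$. Since $j\ge0$, we also have $\|\nabla g_j\|_1\lesssim(1+a)T$.

For $l\ge0$, define
$$Q_lg=\sum_{\nu\in\mathbb Z^n}\Big(\int_{2^{-l}(\nu+[0,1)^n)}g\Big)\,\Lambda_{l,\nu_1}\otimes\dots\otimes\Lambda_{l,\nu_n},$$
and put $Q_{-1}=0$. The operator $Q_l$ is an $L^1$-contraction, is local at scale $2^{-l}$, and reproduces constants. By Poincaré's inequality, $\|Q_lg-g\|_1\lesssim2^{-l}\|\nabla g\|_1$.

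The function $(Q_l-Q_{l-1})g_j$ is continuous, and on each dyadic cube of side $2^{-l}$ it is affine in each variable. It is therefore a combination of the tensor products above, with $|\nu|\lesssim2^lT$. The $\ell^1$-norm of its coefficients is comparable to its $L^1$-norm, which is $O((1+a)\min(1,2^{-l}T))$.

Each tensor product contributes the operator $\prod_{r=1}^n\int\Lambda_{j+l,\nu_r}(t)e^{itA_r}dt$. By (1.9) and Lemma 2.5,
$$\mathcal R(W(k_j))\lesssim(1+a)\sum_{l\ge0}\min(1,2^{-l}T)(l+\log T)^n\lesssim(1+a)(\log T)^{n+1}.\qquad∎$$

## 2.3 Functional calculus for the harmonic oscillator of a $\Theta$-Weyl tuple

**Theorem 2.7.** *Let $(A_1,\dots,A_n)$ be a $\Theta$-Weyl tuple on a UMD space. Then $\mathcal A-\alpha$ has a Hörmander calculus of every order $s>\frac n2$. For every $\Theta$ and every $\frac12<s<\frac n2$, this fails for the universal tuple on $L^q(\mathbb R^n)$ when $q$ is close to $1$.*

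*Proof.* Lemma 2.2 and Proposition 2.6 give (2.2) for every $\sigma>\frac n2$.

Suppose that $\Theta=0$. The constants in Proposition 2.3 are then unchanged when $A$ is replaced by $tA$. Its conclusion therefore holds for all $F\in C_c^\infty(0,\infty)$, and Lemma 2.4 applies.

If $\Theta\ne0$, rescale so that $\alpha\ge1$. Split $f\in C_c^\infty(0,\infty)$ smoothly as $f_0+f_1$, with supports in $(0,2\min\alpha_j)$ and $(\min\alpha_j,\infty)$ respectively. Since $\|f_1(\cdot-\alpha)\|_{(s)}\lesssim\|f\|_{(s)}$, Proposition 2.3 handles $f_1$. By (2.3),
$$f_0(\mathcal A-\alpha)=W(\ell_0)\,W(k_{f_0}^0),$$
where the integrals are taken over $\operatorname{Ran}\Theta$ and $\ker\Theta$. The first factor is a fixed bounded operator. The second is covered by the case $\Theta=0$. Lemma 2.4 again applies.

For optimality, let $z=1+iT$ with $T\ge1$. Then $\|e^{-z\,\cdot/R^2}\|_{(s)}\lesssim T^s$. On the other hand, $e^{-zL/R^2}p_{1/R^2}=p_{(1+z)/R^2}$. By (1.6),
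$$\lim_{R\to\infty}\frac{\|p_{(1+z)/R^2}\|_q}{\|p_{1/R^2}\|_q}\approx T^{n(1/q-1/2)}.$$
Since $e^{z\alpha/R^2}\to1$, a calculus of order $s$ on $L^q$ forces $s\ge n(\frac1q-\frac12)$. ∎

**Corollary 2.8.** *Let $X$ be UMD, $1<p<\infty$ and $s>\frac n2$. Every scalar function $M$ with $\sup_{t>0}\|\eta(|\cdot|)M(t\,\cdot)\|_{W^{s,2}(\mathbb R^n)}<\infty$ is a Fourier multiplier of $L^p(\mathbb R^n;X)$.*

*Proof.* By truncation and dilation, it suffices to treat finite sums $\sum_{j\ge0}M_j(2^{-j}\cdot)$ of smooth dyadic pieces of $M$. The functions $\langle x\rangle^s(|\check M_j|+|\nabla\check M_j|)$ are bounded in $L^2$.

Cut $\check M_j$ smoothly into pieces supported where $\langle x\rangle\approx2^l$. These pieces and their gradients have $L^1$-norm $O(2^{-l(s-n/2)})$. Proposition 2.6, applied to the translation groups for each $l$, gives $\mathcal R(M_j(-i2^{-j}\nabla))\lesssim1$. Bourgain's Littlewood–Paley inequality [Bou86] concludes the proof. ∎

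# Chapter 3. Dispersive estimates and square functions on the Moyal plane

From now on, $\Theta\in M_d(\mathbb R)$ and $\mathcal M=L^\infty(\mathbb R^d_\Theta)$, with trace $\tau$. This algebra is generated by unitaries satisfying $\lambda_u\lambda_{u'}=e^{\frac i2\langle u,\Theta u'\rangle}\lambda_{u+u'}$. The translations $\mathscr T_v$ are the trace-preserving automorphisms with $\mathscr T_v\lambda_u=e^{i\langle u,v\rangle}\lambda_u$.

By [AHKP, Section 4.4], the operators $X_k$ and $\frac1i\partial_k$ form a Weyl tuple of length $n=2d$, with matrix $\Xi=\begin{pmatrix}\Theta&-I\\I&0\end{pmatrix}$. The symbols $W,U,L,p_z,\alpha$ now refer to $\Xi$. Since $\det\Xi=1$, we have $\alpha\ge d$.

For $w=(u,v)$, put $w^l=v-\Theta u$ and $w^r=v$. Then
$$W(w)f=e^{\frac i2\langle u,v\rangle}\lambda_u\mathscr T_{w^r}(f)=e^{\frac i2\langle u,v\rangle}\mathscr T_{w^l}(f)\lambda_u.\tag{3.1}$$
Consequently $W(w)$ is an isometry of every $L^p(\mathcal M)$, and
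$$\begin{gathered}W(w)(afb)=\mathscr T_{w^l}(a)\,W(w)(f)\,\mathscr T_{w^r}(b),\\ |W(w)f|^2=\mathscr T_{w^r}|f|^2,\qquad|(W(w)f)^*|^2=\mathscr T_{w^l}|f^*|^2.\end{gathered}\tag{3.2}$$

## 3.1 Dispersive estimates

The formula
$$(V(u)\varphi)(v)=e^{\frac i2\langle u,v\rangle}\varphi(v-\Theta u)\lambda_u$$
defines a unitary representation of $\mathbb R^d$ on $L^2(\mathbb R^d;L^2(\mathcal M))$, since the two cocycles cancel. For a Schwartz function $k$ on $\mathbb R^{2d}$, put
$$(\mathcal K_k\varphi)(v)=\int k(u,v)(V(u)\varphi)(v)\,du,\qquad[k]=\sup_{\omega\in\mathbb R^{2d}}\big\|\mathcal K_{e^{i\langle\omega,\cdot\rangle}k}\big\|.$$
The quantity $[k]$ will replace the $L^1\to L^\infty$ norm. Clearly $[k]\le\int\sup_v|k(u,v)|\,du$. By Fourier inversion, $[\chi k]\lesssim\|\hat\chi\|_1[k]$.

**Lemma 3.1.** *For $\operatorname{Re}z>0$ and $|z|$ sufficiently small, $[p_z]\lesssim|z|^{-d/2}$.*

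*Proof.* We have $\mathcal K_k\mathcal K_k^*=\mathcal K_{k^\sharp}$, where
$$k^\sharp(u,v)=\int k(u+y,v)\,\overline{k(y,v-\Theta u)}\,dy.$$
Multiplying $k$ by a character does not change $|k^\sharp|$. Hence $[k]^2\le\int\sup_v|k^\sharp|\,du$.

Take $k=p_z$. Write $1/z=a+ib$, and $Z=Z_1+iZ_2$ in (1.6). We have $Z_2=bI+O(|z|)$. The eigenvalues of $Z_1$ are comparable to $a$, because
$$\operatorname{Re}\coth(x+iy)=\frac{\sinh x\cosh x}{\sinh^2x+\sin^2y}.$$

The two arguments in the definition of $k^\sharp$ differ by $e=(u,\Theta u)$. Their midpoint $w$ runs over a translate of $\mathbb R^d\times\{0\}$. Up to a constant of size $|z|^{-2d}$, the integrand is
$$\exp\Big(-\tfrac12\langle Z_1w,w\rangle-\tfrac18\langle Z_1e,e\rangle-\tfrac i2\langle Z_2e,w\rangle\Big).$$
The first $d$ components of $Z_2e$ form a vector $e_1=bu+O(|z||u|)$. Gaussian integration gives, for small $|z|$,
$$|k^\sharp(u,v)|\lesssim|z|^{-2d}a^{-d/2}\,e^{-c(a|u|^2+|e_1|^2/a)}\le|z|^{-2d}a^{-d/2}\,e^{-c'|u|^2/(a|z|^2)}.$$
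The integral over $u$ is $O(|z|^{-d})$. ∎

For invertible $\Theta$, we gain more from the following theorem of Greenleaf and Seeger on one-sided folds [GS94, Theorem 2.1].

> Let $\varphi(x,y)$ be real and smooth near the support of $A\in C_c^\infty(\mathbb R^d\times\mathbb R^d)$. Suppose that wherever $\det\varphi_{xy}=0$, the matrix $\varphi_{xy}$ has corank one, and its determinant has a non-zero derivative either in $y$ along $\ker\varphi_{xy}$ or in $x$ along $\ker\varphi_{xy}^T$. Then the operator with kernel $Ae^{i\Gamma\varphi}$ has $L^2$-norm $O(\Gamma^{-d/2+1/4})$ for $\Gamma\ge1$. The bound is stable under small $C^\infty$ perturbations of $\varphi$ and uniform over bounded sets of amplitudes.

The two alternatives are combined by a partition of unity and by taking adjoints. This theorem is used only to replace $d_\Theta=d$ by $d_\Theta=d+\frac12$.

**Lemma 3.2.** *There is $\beta_0>0$ with the following property. Let $\psi$ range over a bounded set of smooth functions supported in $\frac12\le|t|\le2$. Let $1/N\le\beta\le\beta_0$ and $F(\lambda)=\int\psi(t/\beta)e^{it(N-\lambda)}dt$. Then*
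$$[k_F]\lesssim\beta N^{d/2}(N\beta)^{-d_\Theta/2}.$$

*Proof.* Apply Lemma 3.1 with $z=\epsilon+it$, integrate in $t$, and let $\epsilon\to0$. This gives $[k_F]\lesssim\beta^{1-d/2}$, which is the claim with $d_\Theta=d$.

Now let $\Theta$ be invertible. Conjugation by the unitary $\varphi(v)\mapsto\varphi(v)\lambda_{-\Theta^{-1}v}$ turns $V(u)$ into translation by $\Theta u$. Thus $[k]$ is a constant multiple of the norm of the scalar integral operator with kernel
$$k\big(\Theta^{-1}(x-y),x\big).$$
Characters do not affect this norm, since they factor into functions of $x$ and of $y$.

By (1.6), $p_{it}(w)=c(t)t^{-d}e^{iq_t(w)/4t}$, where $c$ is smooth and $q_t(w)=\langle t|\Xi|\cot(t|\Xi|)w,w\rangle$. With $\Gamma=N\beta$,
$$k_F(\beta\sqrt Nw)=\beta^{1-d}\int\psi(t)c(\beta t)t^{-d}\,e^{i\Gamma(t+q_{\beta t}(w)/4t)}\,dt.$$
For small $\beta$, critical points occur only when $|w|\approx1$, and they are non-degenerate. Stationary phase shows that the last integral equals
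$$\Gamma^{-1/2}\sum_\pm A_\pm(w)e^{\pm i\Gamma\varphi_\beta(w)}+O\big((\Gamma\langle w\rangle)^{-3d}\big).$$
The amplitudes $A_\pm$ are bounded in $C^\infty$ and supported in a fixed annulus. On this annulus, $\varphi_\beta(w)\to|w|$ in $C^\infty$ as $\beta\to0$. The remainder is negligible in Hilbert–Schmidt norm.

We check the fold condition for the limiting phase. In the variables $(x,y)$ it is $\varphi=\sqrt q$, where $q=\langle M(x-y),x-y\rangle+|x|^2$ and $M=(\Theta\Theta^T)^{-1}$. With $\xi=M(x-y)+x$,
$$\varphi_{xy}=-q^{-1/2}\big(I-q^{-1}\xi(x-y)^T\big)M.$$
Since $q-\langle\xi,x-y\rangle=\langle x,y\rangle$, the determinant is a non-vanishing multiple of $\langle x,y\rangle$.

Where $\langle x,y\rangle=0$, the corank is one. The kernel is spanned by $M^{-1}\xi$, and the kernel of the transpose by $x-y$. The corresponding derivatives of $\langle x,y\rangle$ are $|x|^2+\langle M^{-1}x,x\rangle$ and $-|y|^2$. They do not both vanish, since $(x,y)\ne0$.

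The fold estimate and rescaling now give
$$[k_F]\lesssim\beta^{1-d}(\beta\sqrt N)^d\,\Gamma^{-1/2}\,\Gamma^{-d/2+1/4}=\beta^{1-d/2}\Gamma^{-1/4}.\qquad∎$$

## 3.2 Estimates at a single scale

**Proposition 3.3.** *Let $1<p<\infty$, $p\neq2$, and $\epsilon>0$. If $K$ is large enough, then for all $R\ge1$ and all $T$-packets $G$,*
$$\big\|G(\sqrt{\mathcal A}/R)\big\|_{L^p(\mathcal M)\to L^p(\mathcal M)}\lesssim T^{\sigma_p+d\epsilon}.$$

*Proof.* Since $F(\mathcal A)^*=\bar F(\mathcal A)$, it suffices to work on $L^q$, where $\frac1q=\frac12+\delta$. Let $h=\mathsf u|h|$ be a polar decomposition with $\|h\|_q=1$. By density, we may assume that $|h|$ has finite spectrum and support of finite trace. Put
$$T_0=\min(T,R^2),\qquad\rho=T^\epsilon T_0/R,\qquad c_0=6(1+\|\Theta\|).$$
For $\iota>0$, define the weights
$$a=\iota+\rho^{-d}\int_{B_{2c_0\rho}}\mathscr T_v|h^*|^q\,dv,\qquad b=\iota+\rho^{-d}\int_{B_{2c_0\rho}}\mathscr T_v|h|^q\,dv.$$
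Both $a-\iota$ and $b-\iota$ have $L^1$-norm $O(1)$. All estimates below are uniform in $\iota$.

Let $\chi=\chi_0(\cdot/\rho)$, where $\chi_0\colon\mathbb R^{2d}\to[0,1]$ is smooth, supported in $B_3$, and equal to $1$ on $B_2$. For $0\le\operatorname{Re}\zeta\le1$, put
$$h_\zeta=\mathsf u|h|^{q(1+\zeta)/2},\qquad\xi_\zeta(x)=\rho^{-d}\chi(x)\,a^{-\zeta/4}\,\tilde h_\zeta(x)\,b^{-\zeta/4}.$$
Note that $h_{2\delta}=h$. Let $\mu$ be the spectral measure of $L\otimes\mathrm{Id}$ at the vector $\xi_{2\delta}\in L^2(\mathbb R^{2d};L^2(\mathcal M))$.

*Step 1: for every Schwartz function $F$,*
$$\Big|\int F\,d\mu\Big|\lesssim\|F\|_\infty^{1-2\delta}\big(\rho^d[k_F]\big)^{2\delta}.\tag{3.3}$$
The function $\Psi(\zeta)=\langle U(k_F)\xi_\zeta,\xi_{\bar\zeta}\rangle$ is bounded and holomorphic on the strip. If $\operatorname{Re}\zeta=0$, then $\|\xi_\zeta\|_2\lesssim1$, so $|\Psi(\zeta)|\lesssim\|F\|_\infty$. By the three lines theorem, it remains to show that $|\Psi(\zeta)|\lesssim\rho^d[k_F]$ when $\operatorname{Re}\zeta=1$.

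Put $k_x(w)=\chi(x-w)k_F(w)$, $a_x=\mathscr T_{x^l}(a)^{-\zeta/2}$ and $b_x=\mathscr T_{x^r}(b)^{-\zeta/2}$. By (1.5) and (3.2),
$$\Psi(\zeta)=\rho^{-2d}\int\chi(x)\bigg(\int k_x(w)\,\tau\big(h_{\bar\zeta}^*\,a_x\,W(w)(h_\zeta)\,b_x\big)\,dw\bigg)dx.$$
Fix $x\in B_3\rho$, that is, $|x|\le3\rho$. For $w\in\operatorname{supp}k_x$, the points $w^l,w^r,x^l,x^r$ all lie in $B_{c_0\rho}$.

Factor $h_\zeta=YC$ and $h_{\bar\zeta}=Y'C$, where
$$C=|h|^{q/2},\qquad Y=\mathsf u|h|^{q\zeta/2},\qquad Y'=\mathsf u|h|^{q\bar\zeta/2}.$$
For $v\in B_{c_0\rho}$, define
$$\varphi_1(v)=Y'^*a_x\mathscr T_v(Y),\qquad\varphi_2(v)=\mathscr T_v(C)\,b_xC,$$
and extend both functions by zero. By (3.1), $Y'^*a_xW(u,v)(Y)=(V(u)\varphi_1)(v)$ on $\operatorname{supp}k_x$. Hence, by (3.2) and cyclicity of the trace, the inner integral equals
$$\int\tau\big((\mathcal K_{k_x}\varphi_1)(v)\,\varphi_2(v)\big)\,dv.$$

Since $YY^*=|h^*|^q$, we have
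$$\int_{B_{c_0\rho}}\mathscr T_v(YY^*)\,dv\le\rho^d\mathscr T_{x^l}(a).$$
Also $a_x\mathscr T_{x^l}(a)a_x^*=1$. Therefore $\|\varphi_1\|_2^2\le\rho^d\|Y'\|_2^2=\rho^d$. In the same way, $\|\varphi_2\|_2^2\le\rho^d$. Finally, $\|\mathcal K_{k_x}\|\lesssim[k_F]$. This proves (3.3).

*Step 2: estimates for $\mu$.* Apply (3.3) and Lemma 3.1 to $F(\lambda)=e^{-c\lambda/t}$, with $c$ small. This gives
$$\mu([0,t])\lesssim(\rho^2t)^{d\delta},\qquad t\ge1.\tag{3.4}$$

Let $R^2/16\le N\le16R^2$ and $l=R^2/T_0\ge1$. Choose $\phi\in C_c^\infty(-\beta_0/2,\beta_0/2)$ with $\hat\phi\ge1_{[0,1]}$ on $\mathbb R$. Then
$$1_{[N,N+l]}(\lambda)\le l\int\phi(lt)e^{it(N-\lambda)}dt.$$
Split this integral smoothly into a part with $|t|\lesssim1/N$ and dyadic parts with $|t|\approx\beta$, where $1/N\le\beta\le\beta_0/l$.

The first part is $O(T_0^{-1}\langle\lambda/R^2\rangle^{-d})$. By (3.4), its $\mu$-integral is $O((\rho R)^{2d\delta}T_0^{-1})$.

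A dyadic part has supremum $O(l\beta)$. By (3.3) and Lemma 3.2, its $\mu$-integral is
$$O\big((\rho R)^{2d\delta}\,T_0^{-1}(N\beta)^{1-d_\Theta\delta}\big).$$
Since $N\beta\lesssim T_0$, summation gives
$$\mu([N,N+l])\lesssim(\rho R)^{2d\delta}\,T_0^{-\min(1,d_\Theta\delta)}\log T.$$

Write $S=G(\sqrt{\mathcal A}/R)=W(k)$. We have $l\ge R^2/T$, $\rho R=T^\epsilon T_0$, and
$$2d\delta-\min(1,d_\Theta\delta)=2\sigma_p-1\ge0.$$
So (2.1) and (3.4) yield
$$\|U(k)\xi_{2\delta}\|_2^2\lesssim T^{1+d\epsilon}\,T_0^{2\sigma_p-1}\log T\lesssim T^{2\sigma_p+2d\epsilon}.\tag{3.5}$$

*Step 3: conclusion.* If $T\le R^2$, then $k$ is supported in $B_\rho$. Otherwise $\rho=T^\epsilon R$. Since $\Xi$ is invertible, Lemma 2.2 with a weight of order at least $d/\epsilon$ then gives $\int_{|w|>\rho}|k|\lesssim1$. In both cases, (1.5) shows that, for $x\in B_\rho$,
$$\widetilde{Sh}(x)=\rho^d\,a^{\delta/2}\,(U(k)\xi_{2\delta})(x)\,b^{\delta/2}+O_{L^q}(1).$$

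Let $g\in L^2\cap L^{q'}$ with $\|g\|_{q'}\le1$. Average the identity $\langle Sh,g\rangle=\langle\widetilde{Sh}(x),\tilde g(x)\rangle$ over $B_\rho$. The Cauchy–Schwarz inequality gives
$$|\langle Sh,g\rangle|\lesssim1+\|U(k)\xi_{2\delta}\|_2\Big(\rho^{-2d}\int_{B_\rho}\|a^{\delta/2}\tilde g(x)b^{\delta/2}\|_2^2\,dx\Big)^{1/2}.$$
Let $\iota\to0$. The limit of the last factor is $O(1)$ by Hölder's inequality, because $\frac\delta2+\frac1{q'}+\frac\delta2=\frac12$. The result follows from (3.5). ∎

## 3.3 From a single scale to Rademacher bounds

Write $\mathscr T[\phi,t]=\int\phi(v)\mathscr T_{tv}\,dv$. We use two known facts, valid for $1<r<\infty$.

First, if $0\le\phi\lesssim\langle v\rangle^{-d-1}$ and $h_j\ge0$, then for arbitrary $t_j>0$,
$$\Big\|\sum\mathscr T[\phi,t_j]h_j\Big\|_r\lesssim\Big\|\sum h_j\Big\|_r.\tag{3.6}$$
This follows by duality from the maximal ergodic theorem [JX07] for the Poisson semigroup of $\mathcal M$, whose kernel dominates $\phi$.

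Second, Mikhlin's theorem holds for the action $\mathscr T$ on $L^r(\mathcal M)$, by the UMD property and transference.

**Proposition 3.4.** *Let $2<p<\infty$ and $S_j=G_j(2^{-j}\sqrt{\mathcal A})$, where the $G_j$ are $T$-packets. Then, on $L^p(\mathcal M)$,*
$$\mathcal R(S_j)\lesssim T^{1/2}+\log T\,\sup_j\|S_j\|.$$

*Proof.* Write $S_j=W(k_j)$, $\rho_j=2^{-j}T$ and $t_j=2^{-j}T^{-d-1}$.

*Step 1: frequency localisation.* Let $\phi$ be a real Schwartz function with $\hat\phi=1$ on $B_1$ and $\operatorname{supp}\hat\phi\subset B_2$. Put $P_j=\mathscr T[\phi,t_j]$.

The operator $(1-\mathscr T_{t_jv})S_j$ has kernel $k_j-U(0,t_jv)k_j$. By Lemma 2.2, this kernel is supported in $B_{2^{-j}(T+|v|)}$ and has $L^1$-norm $O(|v|)$. Its gradient has $L^1$-norm $O(2^jT^d\langle v\rangle)$. Apply Proposition 2.6 with $CT^d\langle v\rangle$ in place of $T$, and integrate against $|\phi(v)|$. We obtain
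$$\mathcal R((1-P_j)S_j)\lesssim(\log T)^{2d+1}\lesssim T^{1/2}.$$

*Step 2: a local $L^2$ estimate.* We have $\|U(k_j)\|_{2\to2}^2\le\|G_j\|_\infty^2\lesssim T$. Apply this bound to the $L^2(\mathcal M)$-valued function $1_{B_{2\rho_j}}\tilde f\,y$, with $y\in L^{1/\delta}(\mathcal M)$ arbitrary. By (1.5) and the support of $k_j$, we get the operator inequality
$$\int_{B_{\rho_j}}|\widetilde{S_jf}(x)|^2dx\lesssim T\int_{B_{2\rho_j}}|\tilde f(x)|^2dx.$$

Let $\phi_0$ be a fixed smooth probability density with sufficiently small support, and put $\Phi_j=\mathscr T[\phi_0,\rho_j]$. By (3.2),
$$\Phi_j|S_jf|^2\lesssim T\,\mathscr T[1_{B_C},\rho_j]|f|^2.\tag{3.7}$$
Multiplying by $y$ on the left, and using the coordinates $(u,w^l)$, gives the same inequality for $|(S_jf)^*|^2$ and $|f^*|^2$.

*Step 3: the square function.* Consider a finite sequence with $\mathbb E\|\sum\varepsilon_jf_j\|_p^2\le1$. Its row and column square functions are $O(1)$ in $L^p$, and $\sum\|f_j\|_p^p\lesssim1$. Put $r=p/2$, $g_j=P_jS_jf_j$, $h_j=|g_j|^2$, and
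$$Y=\Big\|\sum h_j\Big\|_r^{1/2},\qquad Y_0=\Big(\sum\|g_j\|_p^p\Big)^{1/p}\lesssim\sup_j\|S_j\|.$$
Operator convexity gives $h_j\lesssim\mathscr T[|\phi|,t_j]\,|S_jf_j|^2$. By (3.7) and (3.6), it follows that $\|\sum\Phi_jh_j\|_r\lesssim T$.

The Fourier transform of $v\mapsto\mathscr T_vh_j$ is supported in $B_{4/t_j}$. Hence $(1-\Phi_j)h_j=M_jh_j$, where $M_j=(1-\Phi_j)\mathscr T[\phi,t_j/8]$. The symbol $m_j$ of $M_j$ satisfies
$$|\xi|^{|\gamma|}|\partial^\gamma m_j(\xi)|\lesssim_\gamma\min(1,\rho_j|\xi|)\,1_{\{\rho_j|\xi|\le16T^{d+2}\}}.$$
By Mikhlin's theorem, $\|\sum\pm M_j\|_{r\to r}\lesssim\log T$. Randomising as in Proposition 2.3 and using the Khintchine inequality, we obtain
$$\Big\|\sum M_jh_j\Big\|_r\lesssim\log T\,\Big\|\Big(\sum h_j^2\Big)^{1/2}\Big\|_r\le(\log T)\,Y_0Y.$$
The last step is Hölder's inequality: the column $(h_j)$ is the product of $\operatorname{diag}(g_j^*)$ and the column $(g_j)$.

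Thus $Y^2\lesssim T+(\log T)Y_0Y$, and so $Y\lesssim T^{1/2}+(\log T)Y_0$. The same argument bounds the row square function of $(g_j)$. The Khintchine inequality and Step 1 finish the proof. ∎

# Chapter 4. Functional calculus

## 4.1 Necessary conditions

By duality, we may work on $L^q$ with $\frac1q=\frac12+\delta$. We use the last assertion of Lemma 2.4, together with the elementary inequality
$$\|g\|_q\ge\|g\|_2^{1+2\delta}\,\|g\|_\infty^{-2\delta}.\tag{4.1}$$

Put $\Theta$ in block diagonal form by an orthogonal change of variables. Then $\mathcal M$ and $e^{-z\mathcal A}$ are tensor products over $k$ planes and $m=d-2k$ lines. On a line, the generator is the Hermite operator.

On a plane with parameter $\theta>0$, the algebra is $B(L^2(\mathbb R))$; the normalisation of its trace plays no role. Let $Q=x$ and $P=-i\,d/dx$, and use subscripts $l,r$ for left and right multiplication. The coordinates are $\sqrt\theta\,Q$ and $\pm\sqrt\theta\,P$, and the derivations are commutators with them, multiplied by $\pm i/\theta$. The generator is therefore
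$$H=a(Q_l^2+P_l^2)+b(Q_r^2+P_r^2)-2b(Q_lQ_r+P_lP_r),\qquad a=\theta+\theta^{-1},\quad b=\theta^{-1}.$$

For $\zeta=(\zeta_1,\zeta_2)\in\mathbb C^2$, put $D(\zeta)f=\pi(\zeta_1)f\pi(\zeta_2)^*$. Here $\pi(\zeta_j)$ is the Weyl unitary which translates $Q+iP$ by $\zeta_j$. Let $E_0$ be the projection onto the standard Gaussian, and let $E_\zeta=D(\zeta)E_0$. We have
$$D(\zeta)^*HD(\zeta)=H+\ell_\zeta+\mathsf h(\zeta),\qquad\mathsf h(\zeta)=\theta|\zeta_1|^2+\theta^{-1}|\zeta_1-\zeta_2|^2,\tag{4.2}$$
where $\ell_\zeta$ is the differential of $\mathsf h$ at $\zeta$, evaluated at $(Q_l,P_l,Q_r,P_r)$.

**Proposition 4.1.** *If $\mathcal A-\alpha$ has a Hörmander calculus of order $s$ on $L^q(\mathcal M)$, then $s\ge d\delta$.*

*Proof.* Let $z=1+iT$ with $T\in\mathbb N$. The hypothesis gives
$$\limsup_{R\to\infty}\|e^{-z\mathcal A/R^2}\|_{q\to q}\lesssim T^s.$$
The norm of a tensor product is at least the product of the norms. So it suffices to obtain, as $R\to\infty$, the lower bound $cT^\delta$ on a line and $cT^{2\delta}$ on a plane.

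On a line, test on $e^{-R^2x^2}$. After rescaling, Mehler's formula converges to the Euclidean heat evolution, and $\|e^{z\Delta}e^{-x^2}\|_q\approx T^\delta$.

On a plane, let $\Omega=\frac{\sqrt{\pi\theta}}T\{1,\dots,T\}^2\subset\mathbb C$ and $f_R=\sum_{\zeta\in\Omega^2}E_{R\zeta}$. The coherent states centred at the points of $R\Omega$ are asymptotically orthonormal. Hence the rank-one operator $f_R$ has norm tending to $T^2$.

By (4.2), $\|(R^{-2}H-\mathsf h(\zeta))E_{R\zeta}\|_2\to0$. The $L^2$- and $L^\infty$-norms of $e^{-zH/R^2}f_R$ therefore converge to those of the matrix $M=[e^{-z\mathsf h(\zeta_1,\zeta_2)}]_{\zeta_1,\zeta_2\in\Omega}$.

The entries of $M$ have modulus comparable to $1$, so $\|M\|_2\approx T^2$. Up to diagonal unitaries, $[e^{-iT\mathsf h}]$ is the Fourier matrix of $(\mathbb Z/T\mathbb Z)^2$, which has norm $T$. The matrix $[e^{-\mathsf h}]$ is a contractive Schur multiplier, since Gaussians are positive definite. Thus $\|M\|_\infty\le T$, and (4.1) gives the lower bound $cT^{2\delta}$. ∎

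The next example has rank one on each plane. Its energy is unusually concentrated, while a time average of its evolution has small operator norm.

**Proposition 4.2.** *If $\Theta\ne0$ and $\mathcal A-\alpha$ has a Hörmander calculus of order $s$ on $L^q(\mathcal M)$, then $s\ge\frac38+\frac{d+1}4\delta$.*

*Proof.* *Step 1: the flow on a plane.* Since $[Q_l,P_l]=i=-[Q_r,P_r]$, we have $e^{-itH}D(\zeta)e^{itH}=D(S_t\zeta)$, where
$$S_t=\exp\left(-2it\begin{pmatrix}a&-b\\b&-b\end{pmatrix}\right)=e^{-i\theta t}\left(\cos(2\omega t)I-\frac{i\sin(2\omega t)}\omega\begin{pmatrix}c&-b\\b&-c\end{pmatrix}\right).$$
Here $c=\frac{a+b}2$ and $\omega=\sqrt{c^2-b^2}$. For $j=1,2$, the real-linear map $(x,y)\mapsto(S_t(x,iy))_j$ has Jacobian $-bc\,\omega^{-2}\sin^2(2\omega t)$.

As $\mathsf h$ is non-degenerate, there is $\zeta^*$ with $\ell_{\zeta^*}=P_l+Q_r$. The curve $S_t\zeta^*$ has velocity $(1,i)$ at $t=0$. We can therefore fix an interval $I=[t_1,2t_1]\subset(0,1)$, the same for all planes, on which:

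1. $S_t(\mathbb R\times i\mathbb R)$ is a graph over each factor of $\mathbb C^2$, with bounded slope;
2. both curves $t\mapsto(S_t\zeta^*)_j$ are bi-Lipschitz.

*Step 2: the test element on a plane.* Let $\Lambda$ be large, $R=\Lambda^2$, and $\phi\in C_c^\infty(-1,1)$ with $\|\phi\|_2=1$. Using the unitary Fourier transform, define unit vectors $e_1,e_2$ by
$$e_1(x)=\Lambda^{-1/2}\phi(x/\Lambda)e^{-iax^3/3R},\qquad\hat e_2(y)=\Lambda^{-1/2}\phi(y/\Lambda)e^{iby^3/3R}.$$
Then $\|(RP+aQ^2)e_1\|+\|(RQ+bP^2)e_2\|\lesssim\Lambda$. Moreover, $Qe_1$ and $Pe_2$ are $O(\Lambda)$, while $P^je_1$ and $Q^je_2$ are $O(1)$ for $j=1,2$.

Put $f_0=|e_1\rangle\langle e_2|$ and $f=D(R\zeta^*)f_0$. By (4.2),
$$\|(H-R^2\mathsf h(\zeta^*))f\|_2=\|(H+RP_l+RQ_r)f_0\|_2\lesssim\Lambda.\tag{4.3}$$

After a Fourier transform in the second variable, the kernel of $f_0$ is supported in $[-\Lambda,\Lambda]^2$, and all its derivatives are $O(\Lambda^{-1})$. The kernels of $e^{itH}E_0$, $t\in I$, form a bounded set of Schwartz functions. Integration by parts therefore gives
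$$|\langle e^{-itH}f,E_\zeta\rangle|=|\langle f,D(S_{-t}\zeta)e^{itH}E_0\rangle|\lesssim\Lambda^{-1}\langle\operatorname{dist}(\zeta,\Sigma_t)\rangle^{-6},$$
where
$$\Sigma_t=S_t\big(R\zeta^*+[-\Lambda,\Lambda]\times i[-\Lambda,\Lambda]\big).$$
By property 1,
$$\int_{\mathbb C}|\langle e^{-itH}f,E_\zeta\rangle|\,d\zeta_2\lesssim\Lambda^{-1}\Big\langle\frac{\zeta_1-R(S_t\zeta^*)_1}\Lambda\Big\rangle^{-2},$$
and the same holds with the indices exchanged. By property 2, integration over $t\in I$ gains a factor $\Lambda/R=\Lambda^{-1}$.

Now apply Schur's test in the coherent state representation. For $t\in I$, and for any bounded operator-valued function $g$ on $I$, it gives
$$\|e^{-itH}f\|_\infty\lesssim\Lambda^{-1},\qquad\Big\|\int_Ie^{-itH}f\otimes g(t)\,dt\Big\|_\infty\lesssim\Lambda^{-2}\sup_I\|g(t)\|.\tag{4.4}$$

*Step 3: the tensor product.* On each line, take the function $\Lambda^{1/4}\phi(\Lambda^{1/2}x)$. Its $L^q$-norm is comparable to $\Lambda^{-\delta/2}$, and its image under the Hermite operator is $O(\Lambda)$ in $L^2$. By Mehler's formula, its Schrödinger evolution is $O(\Lambda^{-1/4})$ in $L^\infty$ for $t\in I$.

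Let $\mathbf f$ be the tensor product of the test elements. Then $\|\mathbf f\|_2=1$ and $\|\mathbf f\|_q\approx\Lambda^{-m\delta/2}$. By (4.3), $\|(\mathcal A-N_0)\mathbf f\|_2\lesssim\Lambda$ for some $N_0\approx\Lambda^4$. By Chebyshev's inequality, the spectral measure of $\mathbf f$ gives mass at least $c\Lambda^{-1}$ to some interval $[N,N+1]$ with $N\approx\Lambda^4$.

Fix a non-zero $\psi\ge0$ in $C_c^\infty(I)$, and put $F(\lambda)=\int\psi(t)e^{-it(\lambda-N)}dt$. Since $|F|\gtrsim1$ on $[N,N+1]$, we have $\|F(\mathcal A)\mathbf f\|_2\gtrsim\Lambda^{-1/2}$. As $k\ge1$, (4.4) gives
$$\|F(\mathcal A)\mathbf f\|_\infty\lesssim\Lambda^{-1-k-m/4}.$$
By (4.1) and $d=2k+m$,
$$\|F(\mathcal A)\|_{q\to q}\gtrsim\Lambda^{-1/2+(d+1)\delta}.$$
On the other hand, $F$ is a fixed Schwartz function translated by $N$, so $\|F(\cdot+\alpha)\|_{(s)}\lesssim N^{s-1/2}\approx\Lambda^{4s-2}$. Letting $\Lambda\to\infty$ gives $4s-2\ge-\frac12+(d+1)\delta$. ∎

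## 4.2 Functional calculus for the harmonic oscillator on the Moyal plane

**Theorem 4.3.** *Let $d\ge2$, let $\Theta\in M_d(\mathbb R)$ be skew-symmetric, and let $1<p<\infty$. Put $\delta=|\frac1p-\frac12|$. Let $d_\Theta=d+\frac12$ if $\Theta$ is invertible, and $d_\Theta=d$ otherwise.*

1. *On $L^p(\mathbb R^d_\Theta)$, the operator $\mathcal A-\alpha$ has a Hörmander calculus of every order*
$$s>\sigma_p=\max\Big\{d\delta,\ \frac12+\Big(d-\frac{d_\Theta}2\Big)\delta\Big\}.$$
2. *A calculus of order $s$ requires $s\ge d\delta$. If $\Theta\ne0$, it also requires $s\ge\frac38+\frac{d+1}4\delta$.*
3. *The critical order equals $d\delta$ when $\delta\ge1/d_\Theta$. The calculus of order $s$ is bounded for all $1<p<\infty$ if and only if $s\ge\frac d2$.*

*Proof.* For $p=2$, part 1 is the spectral theorem. By duality, we may otherwise assume $p>2$. Given $s>\sigma_p$, choose $\sigma\in(\sigma_p,s)$. Propositions 3.3 and 3.4 give (2.2), for $K$ large enough.

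Let $f\in C_c^\infty(0,\infty)$, and split $f=f_0+f_1$ as in the proof of Theorem 2.7. Since $\Xi$ is invertible, $f_0(\mathcal A-\alpha)=0$ by (2.3). Since $\alpha\ge1$, Proposition 2.3 applies to $f_1(\cdot-\alpha)$. Lemma 2.4 now proves part 1.

Part 2 is the content of Propositions 4.1 and 4.2. For part 3, note that $\sigma_p=d\delta$ when $\delta\ge1/d_\Theta$. Moreover, $\sigma_p<\frac d2$ for every $1<p<\infty$, while $d\delta\to\frac d2$ as $p\to1$. ∎

The function $(1-\lambda)_+^\nu$ belongs to $\mathrm{Hör}^s_2(\mathbb R_+^*)$ for $s<\nu+\frac12$. The argument of [AHKP, Section 4.3] therefore yields the following consequence. The condition obtained there is $\nu>d$.

**Corollary 4.4.** *Let $d\ge2$, $1<p<\infty$ and $\nu>\sigma_p-\frac12$; any $\nu\ge\frac{d-1}2$ qualifies. Then the Bochner–Riesz means $(1-(\mathcal A-\alpha)/R)_+^\nu$ are uniformly bounded on $L^p(\mathbb R^d_\Theta)$ and converge strongly to the identity as $R\to\infty$.*

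# References

[AHKP] C. Arhancet, L. Hagedorn, C. Kriegler, P. Portal, *The harmonic oscillator on the Moyal-Groenewold plane: an approach via Lie groups and twisted Weyl tuples*, arXiv:2312.06143.

[Bou86] J. Bourgain, *Vector-valued singular integrals and the $H^1$-BMO duality*, in Probability Theory and Harmonic Analysis, Dekker, 1986.

[CGPT23] J. M. Conde-Alonso, A. M. González-Pérez, J. Parcet, E. Tablate, *Schur multipliers in Schatten-von Neumann classes*, Ann. of Math. 198 (2023).

[COSY16] P. Chen, E. M. Ouhabaz, A. Sikora, L. Yan, *Restriction estimates, sharp spectral multipliers and endpoint estimates for Bochner-Riesz means*, J. Anal. Math. 129 (2016).

[DOS02] X. T. Duong, E. M. Ouhabaz, A. Sikora, *Plancherel-type estimates and sharp spectral multipliers*, J. Funct. Anal. 196 (2002).

[Fef73] C. Fefferman, *A note on spherical summation multipliers*, Israel J. Math. 15 (1973).

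[GS94] A. Greenleaf, A. Seeger, *Fourier integral operators with fold singularities*, J. Reine Angew. Math. 455 (1994).

[HNVW16] T. Hytönen, J. van Neerven, M. Veraar, L. Weis, *Analysis in Banach Spaces, Vol. I*, Springer, 2016.

[Hyt10] T. Hytönen, *New thoughts on the vector-valued Mihlin–Hörmander multiplier theorem*, Proc. Amer. Math. Soc. 138 (2010).

[Hyt11] T. Hytönen, *Foundations of vector-valued singular integrals revisited—with random dyadic cubes*, arXiv:1110.5826.

[JX03] M. Junge, Q. Xu, *Noncommutative Burkholder/Rosenthal inequalities*, Ann. Probab. 31 (2003).

[JX07] M. Junge, Q. Xu, *Noncommutative maximal ergodic theorems*, J. Amer. Math. Soc. 20 (2007).

[Kar94] G. Karadzhov, *Riesz summability of multiple Hermite series in $L^p$ spaces*, C. R. Acad. Bulgare Sci. 47 (1994).

[Lai22] X. Lai, *Sharp estimates of noncommutative Bochner–Riesz means on two-dimensional quantum tori*, Comm. Math. Phys. 390 (2022).

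[LL26] X. Lai, S. Liu, *Two-dimensional local smoothing in noncommutative spaces and its applications*, arXiv:2611.30520.

[LR22] S. Lee, J. Ryu, *Bochner-Riesz means for the Hermite and special Hermite expansions*, Adv. Math. 400 (2022).

[NPS23] J. van Neerven, P. Portal, H. Sharma, *Spectral multiplier theorems for abstract harmonic oscillators on UMD lattices*, arXiv:2201.03082.

[Pis98] G. Pisier, *Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps*, Astérisque 247 (1998).

[PX03] G. Pisier, Q. Xu, *Non-commutative $L^p$-spaces*, in Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003.

[See88] A. Seeger, *Some inequalities for singular convolution operators in $L^p$-spaces*, Trans. Amer. Math. Soc. 308 (1988).

[Sik04] A. Sikora, *Riesz transform, Gaussian bounds and the method of wave equation*, Math. Z. 247 (2004).

[Tha93] S. Thangavelu, *Lectures on Hermite and Laguerre Expansions*, Princeton University Press, 1993.

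[Tom75] P. Tomas, *A restriction theorem for the Fourier transform*, Bull. Amer. Math. Soc. 81 (1975).

[Xu22] B. Xu, *Noncommutative analysis of Hermite expansions*, arXiv:2205.02284.
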